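\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Chaos in time for the parabolic Anderson model]{Chaos in time for the parabolic Anderson model on the hypercube with a spin glass potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the parabolic Anderson model $\partial_t v_n=\kappa_n\Delta_n v_n+\xi_n v_n$ on $\{-1,1\}^n$, and the associated mutation-selection model, when $\xi_n$ is the Hamiltonian of the Sherrington--Kirkpatrick model or of any mixed even $p$-spin model. The population starts from a fixed genotype and $\kappa_n=o(n)$. Adaptation takes place on the time scale $\log(n/\kappa_n)$. On this scale we express the growth rate, the fitness and the distance from the founder through the Parisi formula, and we show that they change gradually. At any given time the population lies within distance $o(n)$ of its consensus sequence.

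Our main result is that this sequence moves chaotically. At two distinct times it differs at a positive fraction of the loci, and this fraction stays bounded below however close the times are. At late times the fitness approaches its maximum like $t^{-2}$, while the population becomes orthogonal both to its own past and to the fittest genotype. The proof rests on a new result about spin glasses: ground states are chaotic with respect to the strength of a uniform external field.
\end{abstract}

\section{Introduction and main results}

\subsection{The model.}
Let $\Sigma_n=\{-1,1\}^n$ be equipped with the Hamming distance $d$ and the overlap $R(x,y)=x\cdot y/n=1-2d(x,y)/n$. Fix $o\in\Sigma_n$. The parabolic Anderson model (PAM) with potential $\xi_n$ and diffusion constant $\kappa_n>0$ is
\begin{equation}\label{PAM}
\partial_t v_n(t,x)=\kappa_n\Delta_n v_n(t,x)+\xi_n(x)v_n(t,x),\qquad v_n(0,\cdot)=\delta_o,
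\end{equation}
where $\Delta_nf(x)=\frac1n\sum_{y:\,d(x,y)=1}(f(y)-f(x))$. Let $(X_s)$ be the walk with generator $\kappa_n\Delta_n$ started at $o$, with law $\PP$ and expectation $\EE$. By the Feynman--Kac formula,
\begin{equation}\label{FK}
v_n(t,x)=\EE\Big[\exp\Big(\int_0^t\xi_n(X_s)\,ds\Big)\mathbf 1\{X_t=x\}\Big].
\end{equation}
We write
\begin{equation}
V_n(t)=\sum_{x\in\Sigma_n}v_n(t,x),\qquad u_n(t,x)=\frac{v_n(t,x)}{V_n(t)}.
\end{equation}
The probability vector $u_n(t,\cdot)$ solves the mutation-selection equation of Crow and Kimura \cite{CK70}. It gives the genotype frequencies in an infinite population founded by $o$, in which $x$ has fitness $\xi_n(x)$ and each of the $n$ loci mutates at rate $\kappa_n/n$.

On $\mathbb Z^d$ with an i.i.d.\ potential, the mass of the PAM gathers on a few remote islands \cite{GM90}. For heavy tails it sits at a single site, which is occasionally replaced by a better one \cite{KLMS09,MOS11}; see \cite{K16,K20} for surveys. Avena, G\"un and Hesse \cite{AGH20} initiated the study of \eqref{PAM} on the hypercube, with the aim of understanding evolution before equilibrium. They took constant $\kappa_n$ and i.i.d.\ potentials such as the Random Energy Model (REM). They showed that a population founded at one of the highest sites moves to the highest one at a sharp time of order $n\log n$. The top of the spectrum for the REM with $\kappa_n$ of order $n$ is analysed in \cite{MW23}.

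Independence is essential in these works, but measured fitness landscapes are strongly correlated \cite{VK14}. Spin glass Hamiltonians have long served as the standard landscapes that are both correlated and rugged \cite{A83,APS89}. For them, the rigorous results on $\kappa_n\Delta_n+\xi_n$ that we know concern thermal equilibrium, where this operator is called a transverse-field spin glass; see for instance \cite{LMRW21,MW24}.

In this article we follow the adaptation of a population on such a landscape, from a fixed founder up to nearly maximal fitness. The fitness increases along a deterministic Lipschitz curve, and at each time the population is a single narrow cluster. However, this cluster is replaced by a genetically remote one in every time interval, however short on the scale of adaptation. So the fitness evolves gradually while the genotype does not.

Our starting point is an idea of Krug and Karl \cite{KK03}. At small mutation rates, the dominant genotype should maximize elapsed time times fitness, minus a cost proportional to the distance from the founder. Their approximation was studied for uncorrelated landscapes in \cite{KK03,JK05} and for block landscapes in \cite{SJ10}. Rigorous small-mutation limits for fixed $n$ appear in \cite{KB19}. We justify the approximation for $n\to\infty$, which is not difficult. It turns time into the inverse strength of an external field, and most of our work lies in understanding how the ground state of a spin glass depends on this strength.

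\emph{Notation.} The law and expectation of the potential are $P$ and $E$. An event holds \emph{with high probability} (w.h.p.) if its $P$-probability tends to $1$ as $n\to\infty$. Constants $c,C>0$ do not depend on $n$ and may change from line to line.

\subsection{The potential}
Let $\xi_n$ be a centred Gaussian field with
\begin{equation}
E\,\xi_n(x)\xi_n(y)=n\zeta(R(x,y)),\qquad \zeta(s)=\sum_{p\ge2\text{ even}}c_p^2s^p,
\end{equation}
where $0<\sum_p2^pc_p^2<\infty$. This is the mixed even $p$-spin model. The Sherrington--Kirkpatrick (SK) model is the case $\zeta(s)=s^2/2$. The law of $\xi_n$ is invariant under the symmetries of $\Sigma_n$, so the choice of $o$ plays no role. For $h\in\R$ put
\begin{equation}
H_h(x)=\xi_n(x)+h\,x\cdot o .
\end{equation}

Let $\cU$ be the set of nondecreasing, right-continuous, integrable functions $\gamma:[0,1)\to[0,\infty)$. For $\gamma\in\cU$ let $\Phi_\gamma$ solve
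\begin{equation}\label{PDE}
\partial_s\Phi+\frac{\zeta''(s)}2\big(\partial_x^2\Phi+\gamma(s)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x|,
\end{equation}
and set
\begin{equation}
\cP(\gamma,h)=\Phi_\gamma(0,h)-\ell(\gamma),\qquad \ell(\gamma)=\frac12\int_0^1s\zeta''(s)\gamma(s)\,ds .
\end{equation}
The zero-temperature Parisi formula \cite{AC17} states that
\begin{equation}\label{Parisi}
\lim_{n\to\infty}\frac1nE\max_{\Sigma_n}H_h=M(h):=\min_{\gamma\in\cU}\cP(\gamma,h).
\end{equation}
The minimizer is unique \cite{CHL18}, and we call it $\gamma_h$. The function $M$ is even and convex. It is also differentiable (see Lemma \ref{lemM}), and we write $m=M'$.

\subsection{Growth rates}
Throughout, we assume that
\begin{equation}
L_n:=\log(n/\kappa_n)\longrightarrow\infty .
\end{equation}
This includes the constant $\kappa_n$ of \cite{AGH20}, for which $L_n\sim\log n$. For $\tau>0$ we put $h=1/(2\tau)$ and define
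\begin{equation}
f(\tau)=M(h)-h\,m(h),\qquad\rho(\tau)=\frac{1-m(h)}2 .
\end{equation}

\begin{theorem}\label{thmGrow}
For every $\tau>0$, in probability as $n\to\infty$,
\begin{equation}\label{growth}
\frac{\log V_n(\tau L_n)}{nL_n}\longrightarrow\tau M\Big(\frac1{2\tau}\Big)-\frac12
\end{equation}
and
\begin{equation}\label{fitness}
\sum_{x}\Big(\Big|\frac{\xi_n(x)}n-f(\tau)\Big|+\Big|\frac{d(o,x)}n-\rho(\tau)\Big|\Big)u_n(\tau L_n,x)\longrightarrow0 .
\end{equation}
The functions $f$ and $\rho$ are locally Lipschitz and strictly increasing. There is $\chi_*\in(0,\infty)$ such that, as $\tau\to\infty$,
\begin{equation}\label{late}
M(0)-f(\tau)\sim\frac{\chi_*}{8\tau^2},\qquad\frac12-\rho(\tau)\sim\frac{\chi_*}{4\tau}.
\end{equation}
\end{theorem}

\subsection{Localization and chaos}
The \emph{consensus sequence} $z_n(\tau)$ carries at each locus the allele that is more frequent under $u_n(\tau L_n,\cdot)$, with ties broken arbitrarily. Equivalently, it minimizes the mean distance to the population.

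\begin{theorem}\label{thmLoc}
For every $\tau>0$, in probability as $n\to\infty$,
\begin{equation}
\frac1n\sum_xd\big(z_n(\tau),x\big)\,u_n(\tau L_n,x)\longrightarrow0 .
\end{equation}
\end{theorem}

The next theorem is our main result. Note that the constant $c$ in part (i) does not depend on $|\tau-\tau'|$.

\begin{theorem}\label{thmChaos}\
\begin{itemize}
\item[(i)] For every compact interval $I\subset(0,\infty)$ there is $c>0$ such that, for all $\tau\ne\tau'$ in $I$, w.h.p.
\begin{equation}
d\big(z_n(\tau),z_n(\tau')\big)\ge cn .
\end{equation}
\item[(ii)] For every $\e>0$ and $K>1$ there is $\tau_0$ such that, for all $\tau\ge\tau_0$ and $\tau'\ge K\tau$, w.h.p.
\begin{equation}
\big|R\big(z_n(\tau),z_n(\tau')\big)\big|\le\e\quad\text{and}\quad\big|R\big(z_n(\tau),x^*\big)\big|\le\e
\end{equation}
for every maximizer $x^*$ of $\xi_n$.
\end{itemize}
\end{theorem}

Divide a time interval $[\tau L_n,\tau'L_n]$ into $k$ equal parts, apply (i) to each, and let $k\to\infty$. It follows that the number of substitutions per locus in the consensus sequence tends to infinity in every such interval, although the fitness per locus changes only by $O(\tau'-\tau)$. On an additive landscape, by contrast, each locus is substituted at most once. Part (ii) and \eqref{late} show that the population reaches almost maximal fitness without approaching the fittest genotype.

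\subsection{Chaos in the external field}
For $\e>0$ consider the set of near-maximizers
\begin{equation}
A_n(h,\e)=\{x\in\Sigma_n:\ H_h(x)\ge n(M(h)-\e)\}.
\end{equation}

\begin{theorem}\label{thmField}\
\begin{itemize}
\item[(i)] For every compact interval $J\subset(0,\infty)$ there is $u<1$ with the following property. For all $h\ne h'$ in $J$ there is $\e>0$ such that, w.h.p., $R(x,y)<u$ for all $x\in A_n(h,\e)$ and $y\in A_n(h',\e)$.
\item[(ii)] For all $u,\theta\in(0,1)$ there is $h_0>0$ with the following property. For all $0<h\le h_0$ and $0\le h'\le\theta h$ there is $\e>0$ such that, w.h.p., $|R(x,y)|<u$ for all $x\in A_n(h,\e)$ and $y\in A_n(h',\e)$.
\end{itemize}
\end{theorem}

Chaos in the field was predicted for the SK model by Parisi \cite{P84} and Kondor \cite{Ko89}; see \cite{BC03} for simulations. The closest rigorous results are disorder chaos \cite{Cha14,CHL18}, chaos for random external fields \cite{C14}, and temperature chaos for generic mixtures \cite{Pa16}. To our knowledge, chaos with respect to the strength of a uniform field has not been proved before for the SK model.

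The difficulty is the same as for temperature chaos. The two systems have different Parisi minimizers, whereas the usual two-replica bound is sharp only when these agree. For the fields $h\pm\delta$ we use the single minimizer $\gamma_h$, and compare two responses of order $\delta^2$. If the two configurations are optimized freely, they gain at least $c\delta^2n$ over $2M(h)n$. We prove this with a transport argument. If their overlap must be at least $u$, they gain at most $C(1-u)^{1/4}\delta^2n$ to leading order in $\delta$. For $u$ close to $1$ the constrained pair therefore cannot be optimal.

We do not identify the limiting overlap in part (i) of Theorems \ref{thmChaos} and \ref{thmField}. We also obtain no rate for the number of replacements of the population, for which \cite{KK03,LMW10} suggest the order $\sqrt n$.

Section \ref{sec2} derives Theorems \ref{thmGrow}--\ref{thmChaos} from Theorem \ref{thmField} and a lemma on $M$. These two are proved in Section \ref{sec3}.

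\section{Proof of Theorems \ref{thmGrow}, \ref{thmLoc} and \ref{thmChaos}}\label{sec2}

The proof of the first lemma is postponed to Section \ref{sec3}.

\begin{lemma}\label{lemM}
The function $M$ is differentiable, and $m(h)>0$ for $h>0$. Moreover:
\begin{itemize}
\item[(i)] $M(h+\delta)\le M(h)+m(h)\delta+C\delta^2$ for all $h\ge0$ and $\delta\in\R$.
\item[(ii)] For every compact interval $J\subset(0,\infty)$ there is $c>0$ such that
\begin{equation}\label{strong}
M(h+\delta)+M(h-\delta)-2M(h)\ge c\delta^2\qquad\text{whenever }h\pm\delta\in J .
\end{equation}
\item[(iii)] As $h\downarrow0$, $m(h)/h$ converges to some $\chi_*\in(0,\infty)$.
\end{itemize}
\end{lemma}

Since $M$ is convex, (i) shows that $m$ is Lipschitz. By (ii), $|m(h)-m(h')|\ge c|h-h'|$ on $J$.

\begin{lemma}\label{lemLand}
There is $C$ such that, for all $h\ge0$ and $\e\in(0,1)$, the following hold w.h.p.
\begin{itemize}
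\item[(i)] $|\xi_n(x)|\le Cn$ and $|\xi_n(x)-\xi_n(y)|\le C\sqrt{n\,d(x,y)}$ for all $x,y\in\Sigma_n$.
\item[(ii)] $|\max H_h-nM(h)|\le\e n$, and $|R(x,o)-m(h)|\le C\sqrt\e$ for all $x\in A_n(h,\e)$.
\end{itemize}
\end{lemma}

\begin{proof}
The variance of $\xi_n(x)-\xi_n(y)$ is at most $4\zeta'(1)d(x,y)$, so (i) follows from a union bound. The first claim of (ii) follows from \eqref{Parisi} and Gaussian concentration. Apply it also at the fields $h\pm\delta$ with $\delta=\sqrt\e$. For $x\in A_n(h,\e)$, Lemma \ref{lemM}(i) then gives
\[
\pm\delta R(x,o)=\frac{H_{h\pm\delta}(x)-H_h(x)}n\le M(h\pm\delta)-M(h)+2\e\le\pm\delta m(h)+C\e .\qedhere
\]
\end{proof}

The next lemma involves no randomness in the potential. Fix $\tau>0$ and write $L=L_n$, $t=\tau L$ and $h=1/(2\tau)$. Put
\begin{equation}\label{score}
S(x)=t\xi_n(x)-L\,d(o,x)=tH_h(x)-\frac{nL}2,\qquad S^*=\max_{\Sigma_n}S .
\end{equation}
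Let $\langle\cdot\rangle$ denote the probability measure on paths $(X_s)_{s\le t}$ whose density with respect to $\PP$ is proportional to $\exp(\int_0^t\xi_n(X_s)ds)$. By \eqref{FK}, the law of $X_t$ under this measure is $u_n(t,\cdot)$.

\begin{lemma}\label{lemPath}
Fix $B$ and $\e\in(0,1)$. Uniformly over all potentials with $|\xi_n|\le Bn$,
\begin{equation}\label{mass}
\log V_n(t)=S^*+O(n\log L).
\end{equation}
Moreover, with $\langle\cdot\rangle$-probability $1-o(1)$, the path visits a point $y$ such that
\begin{equation}\label{three}
S(y)\ge S^*-\e nL,\qquad d(X_t,y)\le\e n,\qquad\frac1t\int_0^td(X_s,y)\,ds\le3\e n .
\end{equation}
\end{lemma}

\begin{proof}
Each locus jumps at rate $e^{-L}$. Let $x$ maximize $S$. Suppose that each locus at which $x$ and $o$ differ jumps once during $[0,1]$, and that no other jump occurs before time $t$. This has $\PP$-probability $e^{-Ld(o,x)-\kappa_nt}$. Since $\kappa_nt=n\tau Le^{-L}=o(n)$, we get
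\begin{equation}\label{lower}
\log V_n(t)\ge S^*-2Bn-o(n).
\end{equation}

For a general path let $N$ be the number of jumps, and let $y$ be a visited point at which $\xi_n$ is largest. Define the action
\[
\mathcal A=\int_0^t\xi_n(X_s)\,ds-LN .
\]
Then
\begin{equation}\label{deficit}
S^*-\mathcal A=\big(S^*-S(y)\big)+\int_0^t\big(\xi_n(y)-\xi_n(X_s)\big)ds+L\big(N-d(o,y)\big),
\end{equation}
and all three terms on the right are nonnegative.

We have $\PP(N=k)\le(\kappa_nt)^k/k!\le e^nt^ke^{-kL}$. Put $K=4\tau B+4$. For large $n$ we have $t\le e^{L/2}$ and $S^*\ge-tBn$. Hence the paths with $N>Kn$ contribute at most
\[
e^{tBn+n}\sum_{k>Kn}e^{-kL/2}\le e^{S^*-nL}
\]
to $V_n(t)$. For any $a$, the paths with $N\le Kn$ and $\mathcal A\le a$ contribute at most
\[
\sum_{k\le Kn}e^{a+kL}\,\PP(N=k)\le e^{a+O(n\log L)} .
\]
The choice $a=S^*$, together with \eqref{lower}, proves \eqref{mass}. The choice $a=S^*-\e nL$ shows that, with $\langle\cdot\rangle$-probability $1-o(1)$, each term in \eqref{deficit} is at most $\e nL$.

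On this event the first bound in \eqref{three} holds and $N\le d(o,y)+\e n$. So at most $\e n$ jumps follow the first visit to $y$, which gives the second bound. At a time $s$ before this visit, $d(o,X_s)+d(X_s,y)\le N$, and therefore
\[
S^*\ge S(X_s)\ge S(y)-t\big(\xi_n(y)-\xi_n(X_s)\big)+L\big(d(X_s,y)-\e n\big).
\]
It follows that
\[
d(X_s,y)\le2\e n+\tau\big(\xi_n(y)-\xi_n(X_s)\big).
\]
This also holds after the first visit to $y$. Averaging over $s\in[0,t]$ gives the third bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGrow}]
The limit \eqref{growth} follows from \eqref{score}, \eqref{mass} and Lemma \ref{lemLand}. By \eqref{three} and Lemma \ref{lemLand}(i), w.h.p.\ the endpoint satisfies $H_h(X_t)\ge\max H_h-C\sqrt\e\,n$ with $\langle\cdot\rangle$-probability $1-o(1)$. Here $C$ may depend on $\tau$. Consequently, for every $\e>0$,
\begin{equation}\label{near}
\sum_{x\in A_n(h,\e)}u_n(t,x)\longrightarrow1\quad\text{in probability}.
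\end{equation}
By Lemma \ref{lemLand}(ii), every $x\in A_n(h,\e)$ has $d(o,x)/n=\rho(\tau)+O(\sqrt\e)$ and
\[
\frac{\xi_n(x)}n=\frac{H_h(x)}n-hR(x,o)=f(\tau)+O(\sqrt\e).
\]
This proves \eqref{fitness}.

The derivative of $M-hm$ with respect to $h$ is $-hm'$ almost everywhere. So the regularity and monotonicity of $f$ and $\rho$ follow from Lemma \ref{lemM}(i) and (ii). By part (iii), $m(h)\sim\chi_*h$ and $M(h)-M(0)\sim\chi_*h^2/2$, which gives \eqref{late}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLoc}]
Let $X$ and $X'$ be independent samples from $\langle\cdot\rangle$. Gaussian integration by parts yields
\begin{equation}\label{ibp}
E\Big\langle\int_0^t\xi_n(X_s)ds\Big\rangle=n\int_0^t\!\!\int_0^tE\big\langle\zeta(R(X_s,X_r))-\zeta(R(X_s,X_r'))\big\rangle\,ds\,dr .
\end{equation}
The left side is at most $tE\max\xi_n\le Cnt$.

Put $D=(nt)^{-1}\int_0^td(X_s,X_t)ds$. Then $D\le1$, and $E\langle D\rangle\to0$ by \eqref{three}. Since $\zeta$ is Lipschitz on $[-1,1]$, replacing $s$ and $r$ by $t$ in the integrand changes the right side of \eqref{ibp} by at most $Cnt^2E\langle D\rangle$. Also $\zeta(1)-\zeta(R)\ge\zeta(1)(1-R^2)$. Therefore
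\[
E\big\langle1-R(X_t,X_t')^2\big\rangle\le\frac Ct+CE\langle D\rangle\longrightarrow0 .
\]
By \eqref{fitness} and the triangle inequality through $o$, we have $R(X_t,X_t')\ge2m(h)-1-o(1)$ with probability tending to one. Since $m(h)>0$, overlaps near $-1$ are excluded, and so $E\langle d(X_t,X_t')\rangle=o(n)$. The theorem follows because $z_n(\tau)$ minimizes $z\mapsto\langle d(z,X_t)\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmChaos}]
By \eqref{near} and Theorem \ref{thmLoc}, for any $\e,\eta>0$ the point $z_n(\tau)$ lies w.h.p.\ within distance $\eta n$ of $A_n(h,\e/2)$. For small $\eta$, Lemma \ref{lemLand}(i) then gives $z_n(\tau)\in A_n(h,\e)$. Also, w.h.p.\ every maximizer of $\xi_n$ belongs to $A_n(0,\e)$. Part (i) now follows from Theorem \ref{thmField}(i), with $c=(1-u)/2$. Part (ii) follows from Theorem \ref{thmField}(ii), with $\theta=1/K$.
\end{proof}

\section{Proof of the results on the landscape}\label{sec3}

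We first collect the known facts that we use. Let $W_s=\int_0^s\sqrt{\zeta''}\,dB$, where $B$ is a standard Brownian motion. In this section $E$ also denotes the expectation over $B$. Primes on $\Phi$ denote derivatives in $x$.

\smallskip
\emph{Stochastic control} \cite{AC15,AC17,CHL18}. For $\gamma\in\cU$ and a $1$-Lipschitz function $\phi$, let $T_{s,r}\phi$ be the solution at time $s$ of the equation in \eqref{PDE} with terminal value $\phi$ at time $r\ge s$. Then
\begin{equation}\label{control}
T_{s,r}\phi(x)=\sup_{|\alpha|\le1}E\Big[\phi\Big(x+\int_s^r\zeta''\gamma\alpha+W_r-W_s\Big)-\frac12\int_s^r\zeta''\gamma\alpha^2\Big],
\end{equation}
where $\alpha$ runs over progressively measurable processes. Hence $T_{s,r}$ is monotone, is convex in $\phi$, commutes with translations, and depends continuously on $\gamma\in L^1$. The function $\Phi_\gamma(s,x)$ is even and $1$-Lipschitz in $x$, and jointly convex in $(\gamma,x)$.

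\smallskip
\emph{Regularity} \cite{CHL18,E21}. For $s<1$, $\Phi_\gamma(s,\cdot)$ is smooth. Since $|\Phi_\gamma'|\le1$, interior parabolic estimates bound its derivatives of orders $2,3,4$ on $[0,u]\times\R$ in terms of $\zeta$, $u$ and $\gamma(\frac{1+u}2)$ only.

For $h\ge0$ write $\Phi_h=\Phi_{\gamma_h}$, and let $Y=Y^{h,b}$ solve
\[
dY_s=\zeta''(s)\gamma_h(s)\Phi_h'(s,Y_s)\,ds+dW_s,\qquad Y_0=b .
\]
By It\^o's formula, $d\Phi_h'(s,Y_s)=\Phi_h''(s,Y_s)\,dW_s$, and
\begin{equation}\label{chi}
\chi_h(s,b):=E\,\Phi_h''(s,Y_s)=\Phi_h''(0,b)-\int_0^s\zeta''(r)\gamma_h(r)\,E\,\Phi_h''(r,Y_r)^2\,dr .
\end{equation}
In particular, $\chi_h(s,b)$ is nonincreasing in $s$.

\smallskip
\emph{Optimality} \cite{CHL18,E21}. Put $\sigma_s=\Phi_h'(s,Y^{h,h}_s)$ and $\Gamma_h(s)=E\sigma_s^2$. The directional derivatives of $\cP(\cdot,h)$ at its minimizer are nonnegative. This means that
\begin{equation}\label{opt}
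\int_0^1\zeta''(s)\big(\gamma(s)-\gamma_h(s)\big)\big(\Gamma_h(s)-s\big)\,ds\ge0\qquad\text{for all }\gamma\in\cU .
\end{equation}

\smallskip
\emph{The Guerra--Talagrand bound} \cite[Section 15.7]{T11}. Let $\gamma\in\cU$ be a step function, let $b,\delta\in\R$, and let $r\in[0,1]$ be a value of the overlap on $\Sigma_n^2$. Then
\begin{equation}\label{GT}
\frac1nE\max_{R(x,y)=r}\big\{H_{b+\delta}(x)+H_{b-\delta}(y)\big\}\le2\,T_{0,r}\phi_r(b)-2\ell(\gamma),
\end{equation}
where
\[
\phi_r(x)=\tfrac12\big(\Phi_\gamma(r,x+\delta)+\Phi_\gamma(r,x-\delta)\big).
\]
This is the limit $\beta\to\infty$ of Talagrand's two-dimensional bound, with the following parameters. The Lagrange multiplier is zero. The matrix path has diagonal entries $s$ and off-diagonal entries $\min(s,r)$. The exponents are $\gamma(s)/(2\beta)$ for $s<r$ and $\gamma(s)/\beta$ for $s\ge r$. Above level $r$ the two Gaussian fields are then independent, and the recursion produces $2\phi_r$. Below level $r$ they coincide, and it produces $2T_{0,r}\phi_r$. The correction term is
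\[
\frac12\Big(4\int_0^rs\zeta''\frac\gamma2+2\int_r^1s\zeta''\gamma\Big)=2\ell(\gamma).
\]

\smallskip
We begin with estimates that are uniform in the field.

\begin{lemma}\label{lemUnif}
Put $x_0=2\sqrt{\zeta'(1)}$.
\begin{itemize}
\item[(i)] $\Phi_\gamma'(s,x)\ge1/2$ for all $\gamma\in\cU$, $s<1$ and $x\ge x_0$.
\item[(ii)] For $u\in(0,1)$, the number $\gamma_h(u)$ and the derivatives of $\Phi_h$ of orders $1$ to $4$ on $[0,u]\times\R$ are bounded uniformly in $h\ge0$.
\item[(iii)] For $u\in(0,1)$ there is $c>0$ such that $\chi_h(s,b)\ge c$ for all $h\ge0$, $s\le u$ and $|b|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
For the lower bound below take $\alpha=\pm1$ in \eqref{control}, and for the upper bound use $|\alpha|-\alpha^2/2\le1/2$:
\begin{equation}\label{sandwich}
0\le\Phi_\gamma(s,x)-|x|-\frac12\int_s^1\zeta''\gamma\le\sqrt{\zeta'(1)} .
\end{equation}
Thus $\Phi_\gamma(s,x_0)-\Phi_\gamma(s,0)\ge x_0/2$, and (i) follows by convexity.

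The lower bound in \eqref{sandwich} also gives
\[
h+\frac12\int_0^1(1-s)\zeta''\gamma_h\le\cP(\gamma_h,h)=M(h)\le M(0)+h .
\]
Since $\gamma_h$ is nondecreasing, $\gamma_h(u)$ is bounded uniformly in $h$ for each $u<1$. This proves (ii).

For (iii) it suffices to take $s=u$. The function $g=\Phi_h''(u,\cdot)$ is nonnegative and bounded, and $\int_0^{x_0}g\ge1/2$ by (i). Hence $Eg(b+W_u)\ge c$. The drift of $Y$ is bounded on $[0,u]$, so Girsanov's theorem and the Cauchy--Schwarz inequality give $(Eg(b+W_u))^2\le C\,Eg(Y_u)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemM}]
Fix $h\ge0$. The convex function $M$ lies below the smooth function $\cP(\gamma_h,\cdot)$ and touches it at $h$. So $M$ is differentiable at $h$, with
\begin{equation}\label{m}
m(h)=\Phi_h'(0,h).
\end{equation}
Part (i) follows from the bound on $\Phi_h''$. Since $\Phi_h'(0,0)=0$, Lemma \ref{lemUnif}(ii) and (iii) give
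\begin{equation}\label{mbounds}
c\min(h,1)\le m(h)\le Ch .
\end{equation}

\smallskip
\emph{Part (ii).} Since $\sigma$ is a martingale, $\Gamma_h(s)\ge\sigma_0^2=m(h)^2$. Put $q=\min(\frac12,\min_Jm^2)>0$, and let $h\in J$. With $\gamma=\gamma_h\mathbf 1_{[q,1)}$, inequality \eqref{opt} reads
\[
\int_0^q\zeta''(s)\gamma_h(s)(\Gamma_h(s)-s)\,ds\le0 .
\]
As $\Gamma_h(s)>s$ for $s<q$, we conclude that $\gamma_h$ vanishes on $[0,q)$ for every $h\in J$.

Let $w=\zeta'(q)$ be the variance of $W_q$. For $p\in(0,1)$ let $y(p,h)$ be the $p$-quantile of $|h+W_q|$. If $\gamma$ vanishes on $[0,q)$, then by evenness
\begin{equation}\label{quantile}
\cP(\gamma,h)=\int_0^1\Phi_\gamma\big(q,y(p,h)\big)\,dp-\ell(\gamma).
\end{equation}
Differentiating the relation $P(|h+W_q|\le y)=p$ gives
\[
\partial_hy=\tanh\frac{hy}w,\qquad\partial_h^2y=\frac{y+h\,\partial_hy}{w\cosh^2(hy/w)} .
\]
So every quantile is increasing and strictly convex in $h\ge0$.

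Choose a compact interval $Q\subset(0,1)$ of positive length on which $y(\cdot,0)\ge x_0$. On $Q\times J$ we have $y\ge x_0$ and $\partial_h^2y\ge c$. If $h\pm\delta\in J$, it follows that
\[
\bar y(p):=\frac{y(p,h+\delta)+y(p,h-\delta)}2\ge y(p,h)+\frac c2\,\delta^2\,\mathbf 1_Q(p).
\]
Put $\bar\gamma=(\gamma_{h+\delta}+\gamma_{h-\delta})/2\in\cU$. We use \eqref{quantile} and joint convexity, and then Lemma \ref{lemUnif}(i):
\begin{align*}
\frac{M(h+\delta)+M(h-\delta)}2&\ge\int_0^1\Phi_{\bar\gamma}\big(q,\bar y(p)\big)\,dp-\ell(\bar\gamma)\\
&\ge\cP(\bar\gamma,h)+\frac c4|Q|\delta^2\ \ge\ M(h)+\frac c4|Q|\delta^2 .
\end{align*}

\smallskip
\emph{Part (iii).} The functions $\Phi_h(0,\cdot)$ are even and have uniformly bounded fourth derivatives. Hence the functions $y\mapsto\cP(\gamma_h,\sqrt y)$ have uniformly bounded second derivatives. Their minimum over $h\ge0$ is $M(\sqrt y)$, so $M(\sqrt y)-Cy^2$ is concave. The derivative $m(\sqrt y)/(2\sqrt y)$ therefore has a limit as $y\downarrow0$. By \eqref{mbounds} this limit is positive and finite.
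\end{proof}

The next lemma contains the two properties of $\gamma_h$ that cause chaos. The function $\chi_h(u,h)$ measures the response to a field when only rearrangements of overlap at least $u$ are allowed, as Lemma \ref{lemPair} will show.

\begin{lemma}\label{lemChi}\
\begin{itemize}
\item[(i)] There is $C$ such that $\chi_h(u,h)\le C(1-u)^{1/4}$ for all $h\ge0$ and $u\in[7/8,1)$.
\item[(ii)] $\liminf_{h\downarrow0}\gamma_h(s)>0$ for every $s\in(0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $F_h(t)=\int_t^1\zeta''(s)(\Gamma_h(s)-s)\,ds$. Taking $\gamma=\gamma_h+\mathbf 1_{[t,1)}$ in \eqref{opt} shows that $F_h\ge0$. Taking $\gamma=0$ and $\gamma=2\gamma_h$ shows that $\int F_h\,d\gamma_h=0$. Thus $F_h$ vanishes on the support of $d\gamma_h$.

\smallskip
\emph{Part (i).} Let $s\ge3/4$. Since $\Gamma_h$ is nondecreasing and $F_h(2s-1)\ge0$,
\[
\zeta''(\tfrac12)(1-s)\big(1-\Gamma_h(s)\big)\le\int_{2s-1}^1\zeta''(1-\Gamma_h)\le\int_{2s-1}^1\zeta''(r)(1-r)\,dr\le2\zeta''(1)(1-s)^2 .
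\]
Hence $1-\Gamma_h(s)\le C(1-s)$.

Now take $s=2u-1$, and let $\epsilon\in\{-1,1\}$ be the sign of $\sigma_s$. Since $\sigma$ is a martingale with values in $[-1,1]$,
\[
E|\sigma_u-\epsilon|=E|\sigma_s-\epsilon|=E\big(1-|\sigma_s|\big)\le1-\Gamma_h(s).
\]
As $|\sigma_u-\sigma_s|\le2$, this gives $E|\sigma_u-\sigma_s|^{4/3}\le C(1-s)$. By \eqref{chi}, the It\^o isometry and H\"older's inequality,
\begin{align*}
\zeta''(\tfrac12)(u-s)\chi_h(u,h)&\le\int_s^u\zeta''(r)\chi_h(r,h)\,dr\\
&=E(\sigma_u-\sigma_s)(W_u-W_s)\le C(1-s)^{3/4}(1-s)^{1/2}.
\end{align*}
Since $1-s=2(u-s)=2(1-u)$, part (i) follows.

\smallskip
\emph{Part (ii).} This is a version, stable under $h\downarrow0$, of the fact that the zero-field Parisi measure has the origin in its support \cite{AC15b}. Suppose that $h_k\downarrow0$ and $\gamma_{h_k}(s)\to0$. By Lemma \ref{lemUnif}(ii) we may pass to a subsequence along which $\gamma_{h_k}$ converges to a nondecreasing function $\gamma$ at its continuity points, and $\Gamma_{h_k}$ converges to a function $\Gamma$ locally uniformly on $[0,1)$. Put $q=\sup\{r:\gamma(r)=0\}\in[s,1]$.

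Fix $r'\in(0,q)$. Along a further subsequence, $\Phi_{h_k}'(r',\cdot)$ converges locally uniformly to a bounded odd function $g$. On $[0,r']$ the drift and the starting point of $Y^{h_k,h_k}$ tend to zero. So $\sigma_r$ converges in $L^2$ to $E[g(W_{r'})\mid W_r]$ for $r\le r'$. Let $g_j$ be the Hermite coefficients of $g(W_{r'})$. Then
\[
\Gamma(r)=\sum_{j\ge1}g_j^2\Big(\frac{\zeta'(r)}{\zeta'(r')}\Big)^j,\qquad r\le r' .
\]
Thus $\Gamma$ is convex on $[0,q)$ and $\Gamma(0)=0$. Moreover, $\Gamma$ is not the identity there. Otherwise $g_j=0$ for all $j\ge2$, so $g$ would be linear and bounded, and $\Gamma$ would vanish on $[0,r']$.

If $q<1$, there are points $t_k\to q$ in the support of $d\gamma_{h_k}$. They are interior zeros of the nonnegative functions $F_{h_k}$, so $\Gamma_{h_k}(t_k)=t_k$ and hence $\Gamma(q)=q$. If $q=1$, put $t_k=1$ and recall that $\Gamma\le1$. In both cases $F_{h_k}(t_k)=0$, and convexity gives $\Gamma(r)\le r$ on $[0,q)$. Therefore
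\[
0>\int_0^q\zeta''(r)\big(\Gamma(r)-r\big)\,dr=\lim_{k\to\infty}\big(F_{h_k}(0)-F_{h_k}(t_k)\big)\ge0,
\]
which is a contradiction.
\end{proof}

\begin{lemma}\label{lemPair}
For every $u\in(0,1)$ there is $C_u$ such that, for all $h\ge0$, $b\in\R$, $|\delta|\le1$ and $\e>0$, w.h.p.
\begin{equation}\label{pair}
\frac1n\max_{R(x,y)\ge u}\big\{H_{b+\delta}(x)+H_{b-\delta}(y)\big\}\le2\cP(\gamma_h,b)+\delta^2\chi_h(u,b)+C_u|\delta|^3+\e .
\end{equation}
\end{lemma}

\begin{proof}
Let $r\ge u$, and let $\gamma$ be a step function. Since $T_{u,r}$ is convex and commutes with translations, $T_{u,r}\phi_r\le\phi_u$. By monotonicity,
\[
T_{0,r}\phi_r=T_{0,u}T_{u,r}\phi_r\le T_{0,u}\phi_u .
\]
So, for every $r\ge u$, the left side of \eqref{GT} is at most $2T_{0,u}\phi_u(b)-2\ell(\gamma)$. By continuity in $L^1$, this bound also holds for $\gamma=\gamma_h$, which we fix from now on. The overlap takes at most $n+1$ values. By Gaussian concentration, the left side of \eqref{pair} is therefore w.h.p.\ at most $2T_{0,u}\phi_u(b)-2\ell(\gamma_h)+\e$.

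It remains to estimate $\psi(0,b)$, where $\psi(s,\cdot)=T_{s,u}\phi_u-\Phi_h(s,\cdot)$. This function solves
\[
\partial_s\psi+\frac{\zeta''}2\big(\partial_x^2\psi+2\gamma_h\Phi_h'\,\partial_x\psi+\gamma_h(\partial_x\psi)^2\big)=0 .
\]
Put $\lambda=1+\gamma_h(u)$ and $Y=Y^{h,b}$. By It\^o's formula, the drift of $e^{\lambda\psi(s,Y_s)}$ on $[0,u]$ is
\[
\tfrac12\lambda\zeta''(\lambda-\gamma_h)(\partial_x\psi)^2e^{\lambda\psi}\ge0 .
\]
Hence $\psi(0,b)\le\lambda^{-1}\log Ee^{\lambda\psi(u,Y_u)}$. By Lemma \ref{lemUnif}(ii), $\lambda$ is bounded and
\[
\psi(u,x)=\tfrac12\delta^2\Phi_h''(u,x)+O(|\delta|^3),
\]
uniformly in $x$ and $h$. This yields $2\psi(0,b)\le\delta^2\chi_h(u,b)+C_u|\delta|^3$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmField} part (i)]
Let $c$ be the constant in \eqref{strong}. By Lemma \ref{lemChi}(i) we can fix $u<1$ such that $\chi_h(u,h)\le c/2$ for all $h\ge0$. Then fix $\delta_0\in(0,1)$ with $C_u\delta_0\le c/4$. Write the two fields as $h\pm\delta\in J$ with $\delta>0$, and consider $x\in A_n(h+\delta,\e)$ and $y\in A_n(h-\delta,\e)$.

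Suppose that $\delta\le\delta_0$. By \eqref{strong},
\[
\frac{H_{h+\delta}(x)+H_{h-\delta}(y)}n\ge2M(h)+c\delta^2-2\e .
\]
By Lemma \ref{lemPair} with $b=h$, w.h.p.\ the left side is at most $2M(h)+\frac34c\delta^2+\e$ for every pair of overlap at least $u$. If $\e<c\delta^2/12$, we conclude that $R(x,y)<u$.

Suppose next that $\delta>\delta_0$. For small $\e$, Lemma \ref{lemLand}(ii) gives w.h.p.
\[
1-R(x,y)\ge R(x,o)-R(y,o)\ge m(h+\delta)-m(h-\delta)-C\sqrt\e>c\delta_0 .
\]
The claim follows after replacing $u$ by $\max(u,1-c\delta_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmField} part (ii)]
The potential is even, so $H_{h'}(y)=H_{-h'}(-y)$. It therefore suffices to exclude pairs of overlap at least $u$ for the fields $h$ and $h'$, where we now allow $|h'|\le\theta h$. Put $b=(h+h')/2$ and $\delta=(h-h')/2$. Then $|b|\le h$ and $(1-\theta)h/2\le\delta\le h$. All error terms below refer to $h\downarrow0$ and are uniform in $h'$.

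By \eqref{m}, Lemma \ref{lemUnif}(ii) and Lemma \ref{lemM}(iii), we have $\Phi_h''(0,x)=\chi_*+o(1)$ uniformly in $|x|\le h$. Hence
\[
\cP(\gamma_h,b)=M(h)+\frac{\chi_*}2(b^2-h^2)+o(h^2)=M(0)+\frac{\chi_*}2b^2+o(h^2).
\]
By \eqref{chi} and Jensen's inequality,
\[
\chi_h(u,b)\le\Phi_h''(0,b)-\gamma_h(u/2)\int_{u/2}^u\zeta''(r)\chi_h(r,b)^2\,dr .
\]
By Lemma \ref{lemUnif}(iii) and Lemma \ref{lemChi}(ii), the right side is at most $\chi_*-c$ for small $h$, with $c>0$ depending only on $\zeta$ and $u$. So the right side of \eqref{pair} is at most
\[
2M(0)+\chi_*(b^2+\delta^2)-c\delta^2+o(h^2)+\e .
\]
On the other hand, Lemma \ref{lemM}(iii) gives
\[
M(h)+M(h')=2M(0)+\chi_*(b^2+\delta^2)+o(h^2).
\]
Take $h$ so small that the two error terms together are below $c\delta^2/2$, and then take $\e<c\delta^2/6$. Then, w.h.p., no pair in $A_n(h,\e)\times A_n(h',\e)$ has overlap at least $u$.
\end{proof}

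\end{document}
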